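\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ELD}{E^{\rm LD}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{Tr}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A derivation of the liquid drop model]{A derivation of the liquid drop model from the many-body Schr\"odinger equation}
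\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gamow's liquid drop model describes a nucleus by a volume energy, a surface tension and a Coulomb repulsion. We derive it from the Schr\"odinger operator of $N$ bosons or fermions with a hard core, an attractive pair potential of large but finite range, and a small charge. The limit $N\to\infty$ is taken at fixed range. We obtain the term of order $N^{2/3}$ in the ground state energy, and the shape of the drop, up to errors that vanish as the range grows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A large nucleus resembles a drop of charged, incompressible fluid. Its density hardly depends on the number $N$ of nucleons. For a given proportion $Z/N$ of protons, its energy is well described by the mass formula of von Weizs\"acker and Bethe \cite{Wei,BetBac},
\begin{equation}\label{eq:BW}
E(N)\approx -a_V N+a_S N^{2/3}+a_C Z^2N^{-1/3}.
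\end{equation}
One expects this behavior to follow from the Schr\"odinger equation when the particles repel each other at short distances and attract each other farther out. We prove that it does for a large class of such forces.

The geometric form of \eqref{eq:BW} is Gamow's liquid drop model \cite{Gam,CMT}. In it a nucleus is a set $\Omega\subset\R^3$ of given volume, with energy
\begin{equation}\label{eq:Gamow}
\Per\Omega+D(\1_\Omega),\qquad D(w):=\frac12\iint\frac{w(x)\,w(y)}{|x-y|}\,dx\,dy .
\end{equation}
This minimization problem is now well understood \cite{KnuMur,LuOtt,FraLie,FraNam,ChoRuo}. Chodosh and Gianocca \cite{ChoGia} recently showed that balls are the minimizers up to the conjectured critical volume, and that there is no minimizer beyond it.

Much less is known about how the model arises from quantum mechanics. It has been obtained as a limit of Thomas--Fermi--Dirac--von Weizs\"acker functionals \cite{AAB}, which are themselves effective theories. For the $N$-body problem, the volume term is given by the thermodynamic limit \cite{Rue}. Lieb \cite{Lie}, extending the theorem of Lebowitz and Penrose \cite{LebPen}, computed the bulk thermodynamics in the limit of a long-range attraction. To our knowledge the next term has not been derived for any self-bound quantum system in the continuum with a fixed pair potential, even as to its order of magnitude.

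We consider hard-core particles with an arbitrary bounded short-range interaction and an attraction $-\ell^{-3}J(x/\ell)$. The hard-core square well is an example. Each particle has squared charge $\lambda\ell/N$, which makes the last two terms of \eqref{eq:BW} comparable. Our \emph{main result} is that the ground state energy equals
\begin{equation}\label{eq:formal}
e_\ell N+\ell N^{2/3}\Big(\inf_{\rho_0|\Omega|=1}\big\{\sigma\Per\Omega+\lambda\rho_0^2D(\1_\Omega)\big\}+\text{error}\Big),
\end{equation}
where the error tends to zero when \emph{first} $N\to\infty$ and \emph{then} $\ell\to\infty$. Here $e_\ell$ is the exact energy per particle of uncharged infinite matter. The density $\rho_0$ and the surface tension $\sigma>0$ are those of van der Waals theory. We also show that the particles fill an almost optimal set $\Omega$.

The difficulty lies in the order of the limits. The number $e_\ell$ is not known explicitly. Any approximation made throughout the drop produces an error proportional to $N$, which hides the surface term. Moreover, a wave function is a superposition of drops of different shapes, and localizing the density everywhere on the scale $\ell$ also costs an energy proportional to $N$.

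For classical lattice spins at positive temperature, the van der Waals surface tension was derived in a joint limit in \cite{ABCP}, and with the thermodynamic limit taken first in \cite{BBBP}. See \cite{BIV} for the subsequent work on the Wulff construction. For classical particles in the continuum, phase transitions at a finite Kac range were established in \cite{LMP,HJLP}. We borrow coarse graining and contours from this literature. For the ideal Fermi gas, the energy relative to the homogeneous state is bounded below by a functional of the density, with no error proportional to the volume \cite{FLLS}. We need a bound of this kind for an interacting liquid whose ground state is unknown.

Two observations provide it. First, the part of a state inside a region $B$ can be inserted into a hole of shape $B$ cut out of a ground state of the homogeneous system. The variational principle then bounds its energy from below, with an error proportional to the area of $B$. This gives one operator inequality for each possible position of the interface. Second, a family of inequalities $H\geq G_j(X)$ implies $H\geq\max_jG_j(X)$, up to a gradient term and an entropy term. For large interfaces both terms are small compared with the area.

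Section~\ref{sec:results} contains the precise statements. The two observations are developed in Sections~\ref{sec:bulk} and~\ref{sec:interface}. Section~\ref{sec:vdW} concerns only the van der Waals functional, and Section~\ref{sec:proof} completes the proofs.

\section{Statement of the main results}\label{sec:results}

\subsection{The Hamiltonian and the surface tension}
We consider $N$ identical bosons or fermions in $\R^3$, with $q\geq1$ internal states and a hard core of diameter $b\in(0,1)$. A wave function is a symmetric, respectively antisymmetric, element of
$$
H^1_0\Big(\{X=(x_1,\dots,x_N):\ |x_i-x_j|>b\text{ for }i\neq j\},\ (\mathbb C^q)^{\otimes N}\Big).
$$
Operators are understood as quadratic forms on this space.

Let $v$ be a bounded, even, measurable real function that vanishes for $|x|\geq1$. Let $J\geq0$ be a bounded, radial, Riemann integrable function that vanishes for $|x|\geq1$ and is bounded away from zero near the origin. We put $a:=\int J$ and, for $\ell\geq1$ and $\lambda\geq0$,
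\begin{align*}
H^0_N&:=\sum_{i=1}^N-\Delta_i+\sum_{i<j}v(x_i-x_j),\\
H_N^{\ell,\lambda}&:=H^0_N-\frac1{\ell^3}\sum_{i<j}J\Big(\frac{x_i-x_j}\ell\Big)+\frac{\lambda\ell}N\sum_{i<j}\frac1{|x_i-x_j|}.
\end{align*}
Let $E_{\ell,\lambda}(N)$ be the bottom of the spectrum of $H_N^{\ell,\lambda}$. The sequence $E_{\ell,0}(N)$ is subadditive, and the hard core gives $E_{\ell,0}(N)\geq-CN$. Hence
\begin{equation}\label{eq:e}
e_\ell:=\lim_{N\to\infty}\frac{E_{\ell,0}(N)}N=\inf_{N\geq1}\frac{E_{\ell,0}(N)}N
\end{equation}
exists and is finite.

Let $E^0(n,s)$ be the infimum of $H_n^0$ when the particles lie in a cube of side $s$, at distance at least $1$ from its boundary. We denote by $f$ the largest convex, lower semi-continuous function on $[0,\infty)$ such that
\begin{equation}\label{eq:f}
s^3f(n/s^3)\leq E^0(n,s)\qquad\text{for all $n\geq0$ and $s>0$}.
\end{equation}
This is the ground state energy per unit volume of the reference system. It is finite for small $\rho$ and infinite for large $\rho$, and it satisfies $f(0)=0$ and $f(\rho)\geq-C\rho$. We make the following saturation assumption.

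\smallskip
\begin{itemize}
\item[(S)] The function $f(\rho)/\rho-a\rho/2$, extended by continuity to $\rho=0$, attains its minimum $\mu_0$ at a single point $\rho_0$, and $\rho_0>0$.
\end{itemize}

\begin{remark}
For every reference system there is an $a_c<\infty$ such that (S) holds for all $a>a_c$, with at most countably many exceptions. Indeed, the minimum is attained and is a concave function of $a$. Every minimizer $\rho$ gives a supergradient $-\rho/2$, so the minimizer is unique wherever this concave function is differentiable. It is not zero once $a>2(f(\rho)/\rho-f'(0))/\rho$ for some $\rho>0$.
\end{remark}

The function
$$
W(\rho):=f(\rho)-\frac a2\rho^2-\mu_0\rho,\qquad 0\leq\rho\leq\rho_0,
$$
is non-negative and vanishes only at $0$ and $\rho_0$. With $J_1(s):=\int_{\R^2}J(s,z)\,dz$, the van der Waals surface tension is
\begin{equation}\label{eq:sigma}
\sigma:=\inf_\phi\left\{\int_\R W(\phi(s))\,ds+\frac14\iint J_1(s-s')\big(\phi(s)-\phi(s')\big)^2ds\,ds'\right\}.
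\end{equation}
The infimum is over Lipschitz functions $\phi:\R\to[0,\rho_0]$ that equal $0$ near $-\infty$ and $\rho_0$ near $+\infty$. It is strictly positive \cite{AB1}. The liquid drop energy is
$$
\cE_\lambda(\Omega):=\sigma\Per\Omega+\lambda\rho_0^2D(\1_\Omega),\qquad
\ELD(\lambda):=\inf_{\rho_0|\Omega|=1}\cE_\lambda(\Omega).
$$

\subsection{Energy and shape of the drop}

\begin{theorem}[Liquid drop limit, energy]\label{thm:energy}
Assume (S) and let $\lambda\geq0$. Then
\begin{equation}\label{eq:main}
\boxed{\lim_{\ell\to\infty}\ \limsup_{N\to\infty}\ \left|\frac{E_{\ell,\lambda}(N)-e_\ell N}{\ell N^{2/3}}-\ELD(\lambda)\right|=0.}
\end{equation}
\end{theorem}

In particular, for every fixed and sufficiently large $\ell$, the difference $E_{\ell,0}(N)-e_\ell N$ lies between two positive multiples of $N^{2/3}$ for all large $N$.

We compare a configuration $X$ with a set $\Omega$ by means of
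$$
d(X,\Omega):=\sup\left\{\Big|\frac1N\sum_{i=1}^N\psi\big(N^{-1/3}x_i\big)-\rho_0\int_\Omega\psi\Big|\ :\ |\psi|\leq1,\ |\nabla\psi|\leq1\right\}.
$$
Note that $|\rho_0|\Omega|-1|\leq d(X,\Omega)$.

\begin{theorem}[Liquid drop limit, shape]\label{thm:shape}
Assume (S), and let $\lambda\geq0$ and $\tau>0$. For every sufficiently large $\ell$ the following holds. Let $\Psi_N$ be normalized wave functions with
$$
\langle\Psi_N,H_N^{\ell,\lambda}\Psi_N\rangle=E_{\ell,\lambda}(N)+o(N^{2/3})\qquad\text{as }N\to\infty.
$$
Then for all large $N$, with probability at least $1-\tau$ with respect to $|\Psi_N(X)|^2dX$, there is a set $\Omega$ such that
$$
d(X,\Omega)\leq\tau\qquad\text{and}\qquad\cE_\lambda(\Omega)\leq\ELD(\lambda)+\tau.
$$
\end{theorem}

\begin{remark}
We do not prove that $(E_{\ell,\lambda}(N)-e_\ell N)/N^{2/3}$ converges at fixed $\ell$. Our assumptions do not exclude a crystalline bulk, for which one expects the exact surface tension to be slightly anisotropic. As in \eqref{eq:Gamow}, all particles carry the same effective charge, so the asymmetry and pairing terms of the full mass formula are not treated.
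\end{remark}

\subsection{The mass formula}
Balls minimize \eqref{eq:Gamow} at every volume up to $V_*=5(2-2^{2/3})/(2^{2/3}-1)$, by \cite[Thm.~1.1]{ChoGia}. For volumes up to $1$ this was shown in \cite{ChoRuo}. We use this fact only in the following corollary.

\begin{corollary}[Spherical drops]
Assume (S). Let $R_0:=(3/(4\pi\rho_0))^{1/3}$ and $\lambda_*:=V_*\sigma/\rho_0$. For $0\leq\lambda\leq\lambda_*$ we have, with the squared charge $\alpha=\lambda\ell/N$,
$$
E_{\ell,\lambda}(N)=e_\ell N+4\pi R_0^2\,\sigma\ell\,N^{2/3}+\frac35\,\frac{\alpha N^{5/3}}{R_0}+\ell N^{2/3}\,\mathrm{err}(\ell,N),
$$
where $\lim_{\ell\to\infty}\limsup_{N\to\infty}|\mathrm{err}(\ell,N)|=0$. For $\lambda<\lambda_*$, the set $\Omega$ in Theorem~\ref{thm:shape} can be taken to be a ball of radius $R_0$.
\end{corollary}

\begin{proof}
For $\lambda>0$, scaling turns $\ELD(\lambda)$ into the problem \eqref{eq:Gamow} with volume $\lambda\rho_0/\sigma$. For $\lambda=0$ it is the isoperimetric problem. This gives the formula. For $\lambda<\lambda_*$ we write
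$$
\cE_\lambda=(1-\lambda/\lambda_*)\,\sigma\Per+(\lambda/\lambda_*)\,\cE_{\lambda_*}.
$$
The ball minimizes both terms, so the set in Theorem~\ref{thm:shape} has isoperimetric deficit $O(\tau)$. By the quantitative isoperimetric inequality \cite{FMP}, it differs from a ball of radius $R_0$ by a set of measure $O(\sqrt\tau)$. Since $\tau$ is arbitrary, the claim follows.
\end{proof}

\section{The energy of the bulk}\label{sec:bulk}

\subsection{Preliminaries}
From now on $h:=1/\ell$. We measure lengths in units of $\ell$ and energies in units of $\ell^3$. Constants $C,c>0$ depend only on the reference system, $J$ and $\lambda$, unless a subscript shows otherwise. The symbol $o(1)$ refers to $h\to0$. It may depend on the parameters $\epsilon,\delta$ introduced below, but it is uniform in the particle number, the state and the sets involved.

Let $\nu:=h^3\sum_i\delta_{x_i}$, let $M:=h^3N$ be its mass, and let $\nu_U$ be its restriction to $U$. For measures or densities we write $\cJ(m,m'):=\iint J(x-y)\,dm(x)\,dm'(y)$. We define
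\begin{gather*}
\cH^0:=h^3\Big(\sum_i-h^2\Delta_i+\sum_{i<j}v\big((x_i-x_j)/h\big)\Big),\qquad \cH:=\cH^0-\tfrac12\cJ(\nu,\nu),\\
\cG:=\cH-eM,\qquad e:=e_\ell-\tfrac12h^3J(0),\qquad \cC:=h^6\sum_{i<j}|x_i-x_j|^{-1}.
\end{gather*}
Then $(H_N^{\ell,\lambda}-e_\ell N)/(\ell N^{2/3})$ is unitarily equivalent to $M^{-2/3}(\cG+\lambda\cC/M)$. By \eqref{eq:e},
\begin{equation}\label{eq:pos}
\cG\geq0\quad\text{in $\R^3$, for every particle number.}
\end{equation}
We use the same notation on the tori $\T_L=\R^3/L\Z^3$, for integers $L\geq5$.

\subsubsection*{Coarse graining}
A \emph{cell} is a unit cube of the lattice $\Z^3$. We divide each cell into \emph{boxes} of side $r:=1/\lceil h^{-1/4}\rceil$. Cubes are regarded as closed when we speak of touching or of connected components. Otherwise null sets are ignored. The coarse-grained density $u=u_X$ is the average of $\nu$ over each box. It ranges over a countable set of functions, so all choices made below in terms of $u$ are measurable.

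Because of the hard core,
\begin{equation}\label{eq:hc}
\nu(S)\leq C\,|\{x:\dist(x,S)\leq h\}|\qquad\text{for every set $S$.}
\end{equation}
In particular $0\leq u\leq\rho_*$ for some constant $\rho_*\geq\rho_0$. The assumptions on $J$ imply the following.

\smallskip
\begin{itemize}
\item[(J)] Let $m,m'$ be positive measures, each carried by one cell, with mass at most $Cr^3$ in every box. Replacing them by their box averages changes $\cJ(m,m')$ by at most $o(1)$ times the mass of $m$. If the cells do not touch, then $\cJ(m,m')=0$.
\end{itemize}
\smallskip

Since $W\geq0=W(\rho_0)$, the convex function $f$ has a finite left derivative at $\rho_0$. Hence $W$ is Lipschitz on $[0,\rho_0]$. For $\rho>\rho_0$ we set
$$
W(\rho):=\min_{s\geq\rho_0}\Big(f(s)-\frac a2s^2-\mu_0s+|s-\rho|\Big).
$$
Then $W$ is Lipschitz on $[0,\infty)$, vanishes only at $0$ and $\rho_0$, and satisfies
\begin{equation}\label{eq:W}
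f(\rho)\geq W(\rho)+\frac a2\rho^2+\mu_0\rho\quad(\rho\geq0),\qquad W(\rho)\geq c\rho\quad(0\leq\rho\leq\rho_0/2).
\end{equation}
The van der Waals functional in a set $U$ is
$$
\cF(u;U):=\int_UW(u)+\frac14\iint_{U\times U}J(x-y)\big(u(x)-u(y)\big)^2dx\,dy.
$$
We omit $U$ when it is the whole space or torus. In that case
\begin{equation}\label{eq:F}
\cF(u)=\int\Big(W(u)+\frac a2u^2\Big)-\frac12\cJ(u,u).
\end{equation}

\subsubsection*{Localization}
A \emph{state} is a mixture of normalized wave functions, with finite mean kinetic energy. The particle number may vary in the mixture and may be zero. Expectations are denoted by $\av{\cdot}$. A state \emph{lives in $U$} if all its particles are at distance at least $h$ from $U^c$. States living in disjoint sets have an (anti)symmetrized product. In this product the configurations in the different sets are independent, and $\av{\cH^0}$ is additive.

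We use the IMS formula \cite{CFKS}. For a partition of unity $\sum_j\Xi_j^2=1$ on configuration space it reads
\begin{equation}\label{eq:IMS}
\av{\Psi,\cH^0\Psi}=\sum_j\av{\Xi_j\Psi,\cH^0\,\Xi_j\Psi}-h^5\Big\langle\Psi,\sum_j|\nabla\Xi_j|^2\Psi\Big\rangle,
\end{equation}
and the same holds for $\cG$. For a union of boxes $U$ we put
$$
\chi_U:=\sin\vartheta_U,\qquad\vartheta_U(x):=\tfrac\pi2\min\big\{1,\ (h^{-1}\dist(x,U^c)-1)_+\big\}.
$$
A function $F(\nu)$ of hard-core configurations is called \emph{regular} if deleting a particle changes it by at most $Ch^3$. By \eqref{eq:hc}, all the potential terms in $\cG$ are regular.

\begin{lemma}[Cutting]\label{lem:cut}
Let $(U_j)_{j\geq1}$ be a partition of $\R^3$ or $\T_L$ into unions of boxes, and let $T$ be the $2h$-neighborhood of their boundaries. Suppose that $\cH^0\geq F_j(\nu)$ on states living in $U_j$. Suppose also that the $F_j$ are regular with a common constant, and that $F_j(0)=0$ for all but finitely many $j$. Then
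$$
\cH^0\geq\sum_jF_j(\nu_{U_j})-C\nu(T).
$$
\end{lemma}

\begin{proof}
Let $\chi_j=\chi_{U_j}$ and $\chi_0=\cos\sum_j\vartheta_{U_j}$. We apply \eqref{eq:IMS} to the products $\prod_i\chi_{j_i}(x_i)$, which attach a label $j_i\geq0$ to each particle. The localization error is at most $C\av{\nu(T)}$.

In each term the particles with label $0$ lie in $T$. We drop their kinetic energy, and we drop their interactions at the cost $C\nu(T)$. Particles with different positive labels do not interact through $v$. With the other variables frozen, the particles with label $j\geq1$ have a wave function of the correct symmetry that lives in $U_j$. We apply the hypothesis to each of these groups. By regularity, restoring the particles with label $0$ in the arguments of the $F_j$ costs at most $C\nu(T)$.
\end{proof}

\subsection{Mean-field bounds}
The next lemma is a zero temperature form of the estimates in \cite{LebPen,Lie}. Let $T_0$ be the $2h$-neighborhood of the faces of all boxes. By averaging over translations, every wave function has a translate for which
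\begin{equation}\label{eq:translate}
\av{\nu(T_0)}\leq C(h/r)M.
\end{equation}

\begin{lemma}[Mean-field bounds]\label{lem:MF}
The following hold in $\R^3$ and in $\T_L$.
\begin{itemize}
\item[(a)] $\cH-\mu_0M\geq\cF(u)-C\nu(T_0)-o(1)M$.
\item[(b)] Let $U$ be a finite union of cells and let $\varphi:U\to[0,\rho_0]$ be Lipschitz. There is a state living in $U$ with $\av u=\varphi+o(1)$ uniformly on $U$ and
$$
\av\cH\leq\int_Uf(\varphi)-\tfrac12\cJ(\varphi\1_U,\varphi\1_U)+o(1)|U|.
$$
The errors depend on $\varphi$ only through its Lipschitz constant.
\end{itemize}
Moreover, $e=\mu_0+o(1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:f} and \eqref{eq:W}, states living in a single box satisfy
\begin{equation}\label{eq:box}
\cH^0\geq\int\Big(W(u)+\frac a2u^2+\mu_0u\Big).
\end{equation}
The right side is regular. Lemma~\ref{lem:cut}, (J) and \eqref{eq:F} now give (a).

In the original units a box has side $r/h\to\infty$. Filling it with cubes of side $s$, each containing $n$ particles, realizes the density $n/s^3$ and the energy density $E^0(n,s)/s^3$ up to $o(1)$. Mixtures realize convex combinations of these pairs. By the definition of $f$, we obtain for $0\leq\rho\leq\rho_0$ a state living in the box with
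$$
\av M=r^3(\rho+o(1)),\qquad\av{\cH^0}\leq r^3(f(\rho)+o(1)).
$$
This is uniform in $\rho$, since $f$ is continuous on $[0,\rho_0]$. We take the product of such states over the boxes of $U$, with $\rho$ the value of $\varphi$ at the center. Different boxes are independent and $J\geq0$, so $\av{\cJ(\nu,\nu)}\geq\cJ(\av\nu,\av\nu)-Cr^3|U|$. Together with (J) this proves (b).

Finally, (a) and \eqref{eq:translate} give $e\geq\mu_0-o(1)$. The opposite bound follows from \eqref{eq:pos} and (b), with $\varphi=\rho_0$ on a large cube.
\end{proof}

\subsection{Comparison with the homogeneous liquid}
The errors in the next lemma are proportional to the area of a region and not to its volume. We write $I(B):=\cJ(\1_B,\1_{B^c})$.

\begin{lemma}[Bulk energy with surface errors]\label{lem:bulk}
Let $0<\delta<1/2$ and $\bar\rho:=(1-\delta)\rho_0$. For $h\leq h_0(\delta)$ there is a number $t=t(\delta,h)\in[0,1]$ such that the following hold for every finite union of cells $B\subset\R^3$.
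\begin{itemize}
\item[(a)] On states living in $B$,
$$
\cG\geq t\,(M-\bar\rho|B|)+\rho_0\,\cJ(\nu,\1_{B^c})-\tfrac12\rho_0^2I(B)-C\delta\Per B.
$$
\item[(b)] If $t=0$, there is a state living in $B$ with $\av\nu=\bar\rho\chi_B^2\,dx$ and
$$
\av\cG\leq\tfrac12\rho_0^2I(B)+C\delta\Per B,\qquad\Big\langle\int_B|u-\rho_0|\Big\rangle\leq C\delta|B|.
$$
\end{itemize}
\end{lemma}

The number $e+t$ is a chemical potential of infinite matter at density $\bar\rho$. We will show in Section~\ref{sec:t} that $t=0$ for small $\delta$ and $h$.

\begin{proof}
\emph{Step 1. A ground state on the torus.} Let $\gamma_L(\rho)$ be the minimum of $L^{-3}\av\cG$ over states on $\T_L$ with $\av M=\rho L^3$. It is attained, because only finitely many particle numbers are possible and each has a ground state. The function $\gamma_L$ is convex and $\gamma_L(0)=0$.

Lemma~\ref{lem:MF}(a) gives $\gamma_L\geq-o(1)$. Mixing the vacuum with the state of Lemma~\ref{lem:MF}(b) for $\varphi=\rho_0$ gives $\gamma_L\leq o(1)$ on $[0,(1-\delta/2)\rho_0]$. Let $g_L:=\gamma_L(\bar\rho)$ and let $t_L$ be the slope of a supporting line at $\bar\rho$. Then, uniformly in $L$,
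\begin{equation}\label{eq:tL}
t_L=o(1)\qquad\text{and}\qquad g_L\leq t_L\bar\rho.
\end{equation}
Let $\omega$ be a minimizer for $\gamma_L(\bar\rho)$, averaged over translations. It minimizes $\av{\cG-t_LM}$ among all states on $\T_L$. By Lemma~\ref{lem:MF}(a) we have $\av{\cF(u)}_\omega\leq o(1)L^3$. Since $(u-\rho_0)_+\leq\zeta+C_\zeta W(u)$ for every $\zeta>0$, translation invariance yields
\begin{equation}\label{eq:excess}
\Big\langle\int_Q(u-\rho_0)_+\Big\rangle_\omega=o(1)\qquad\text{for every cell $Q$.}
\end{equation}

\emph{Step 2. Restriction to a region.} For a union of cells $U\subset\T_L$, let $\omega_U$ be the localization of $\omega$ by $\chi=\chi_U$ in Fock space \cite{DerGer,Lew}. Explicitly, an $n$-particle component $\omega_n$ contributes
$$
\binom nk\tr_{k+1,\dots,n}(Y\omega_nY),\qquad Y=\chi^{\otimes k}\otimes\big(\sqrt{1-\chi^2}\big)^{\otimes(n-k)},
$$
to the $k$-particle component of $\omega_U$. This state lives in $U$. Its one-body density matrix is $\chi\gamma\chi$, where $\gamma$ is that of $\omega$. Its configuration is obtained by keeping each particle independently with probability $\chi(x_i)^2$. In particular $\av\nu_{\omega_U}=\bar\rho\chi^2dx$. We claim that
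\begin{equation}\label{eq:restrict}
\av\cG_{\omega_U}\leq g_L|U|+\tfrac12\rho_0^2I(U)+o(1)\Per U.
\end{equation}

Since $\gamma$ is translation invariant,
$$
\tr(-\Delta)\chi\gamma\chi=L^{-3}\Big(\tr(-\Delta\gamma)\int\chi^2+\tr\gamma\int|\nabla\chi|^2\Big).
$$
The kinetic part of $\av\cG_{\omega_U}$ is therefore at most $|U|/L^3$ times that of $\av\cG_\omega$, plus $Ch\Per U$.

Let $F$ be the potential part of $\cG$. By regularity and \eqref{eq:hc},
$$
\av F_{\omega_U}\leq\av{F(\nu_U)}_\omega+Ch\Per U.
$$
Assign to each particle its one-body terms and half of its interactions. By translation invariance, the mean amount assigned to the particles in $U$ is $|U|L^{-3}\av F_\omega$. The interaction through $v$ across $\partial U$ is $O(h)\Per U$. Thus
$$
\av{F(\nu_U)}_\omega\leq|U|L^{-3}\av F_\omega+\tfrac12\av{\cJ(\nu_U,\nu_{U^c})}_\omega+Ch\Per U.
$$
Now $u(x)u(y)\leq\rho_0^2+C(u(x)-\rho_0)_++C(u(y)-\rho_0)_+$. At most $C\Per U$ pairs of cells contribute to $\cJ(\nu_U,\nu_{U^c})$. By (J) and \eqref{eq:excess}, its expectation is at most $\rho_0^2I(U)+o(1)\Per U$. This proves \eqref{eq:restrict}.

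If $U$ is a cube of side $L-2$, we may regard $\omega_U$ as a state in $\R^3$. Then \eqref{eq:pos} and \eqref{eq:restrict} give $g_L\geq-C/L$. With $h$ fixed, we choose a sequence $L\to\infty$ along which $g_L\to g$ and $t_L\to t$. By \eqref{eq:tL},
$$
0\leq g\leq t\bar\rho\qquad\text{and}\qquad t\leq1.
$$
If $t=0$, then $g=0$, and $\omega_B$ satisfies the energy bound in (b) for large $L$. The other bound in (b) follows from \eqref{eq:excess} and $|u-\rho_0|=2(u-\rho_0)_++\rho_0-u$, because deleting particles decreases $u$.

\smallskip
\emph{Step 3. Filling a hole.} Let $\Phi$ be a state living in $B$. For large $L$ we regard $B$ as a subset of $\T_L$, put $U=\T_L\setminus B$, and form the product of $\Phi$ and $\omega_U$. The minimality of $\omega$ and \eqref{eq:restrict} give
\begin{align*}
(g_L-t_L\bar\rho)L^3\leq{}&\av{\cG-t_LM-\bar\rho\,\cJ(\nu,\chi_U^2)}_\Phi\\
&+(g_L-t_L\bar\rho)(L^3-|B|)+\tfrac12\rho_0^2I(B)+o(1)\Per B.
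\end{align*}
The terms containing $L^3$ cancel. Replacing $\bar\rho\chi_U^2$ by $\rho_0\1_{B^c}$ costs at most $C(\delta+h)\Per B$. Letting $L\to\infty$ and using $g\geq0$, we obtain (a).
\end{proof}

\section{The energy of an interface}\label{sec:interface}

Throughout this section $\delta$ is fixed, $h\leq h_0(\delta)$ is small, and $t$ is the number from Lemma~\ref{lem:bulk}.

\subsection{An interface in a prescribed position}

\begin{definition}[Patterns]
A \emph{pattern} is a triple $P=(\Lambda,A,B)$ of finite, possibly empty, unions of cells in $\R^3$ such that
\begin{itemize}
\item $A$ and $B$ have no common cell;
\item every cell touching $B$ belongs to $A\cup B$;
\item every cell in $A$ or touching $A$ belongs to $\Lambda$.
\end{itemize}
With $A'$ the union of the cells outside $A$ that touch $A$, we put
$$
u^P:=u\1_A+\rho_0\1_B,\qquad\cR_P(u):=\int_{A'}|u-u^P|.
$$
\end{definition}

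One should think of $B$ as liquid and of $A$ as a layer that separates it from the vacuum. We have $\Per B\leq6|A|$. Each component of $B$ is a maximal connected family of cells outside $A$, and it touches $A$. Hence $B$ is determined by $A$ and by the cells of $B$ in $\Lambda$, and there are at most $3^{|\Lambda|}$ patterns with a given $\Lambda$. From \eqref{eq:F} we get
\begin{multline}\label{eq:FP}
\cF(u^P)=\int_A\Big(W(u)+\frac a2u^2\Big)-\tfrac12\cJ(u\1_A,u\1_A)\\
-\rho_0\,\cJ(u\1_A,\1_B)+\tfrac12\rho_0^2I(B).
\end{multline}

\begin{lemma}[One pattern]\label{lem:one}
There is a constant $C_1\geq1$ such that every pattern $P$ satisfies $\cG\geq G_P+\delta|\Lambda|$, where
$$
G_P(X):=\cF(u^P)+t\big(\nu(B)-\bar\rho|B|\big)-C_1\cR_P(u)-C_1\delta|\Lambda|.
$$
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:cut} to the partition into $B$, the set $V=(A\cup B)^c$, and the boxes of $A$. We use Lemma~\ref{lem:bulk}(a) in $B$, the bound \eqref{eq:pos} in $V$, and \eqref{eq:box} in the boxes. Written as bounds on $\cH^0$, all three have regular right sides. By \eqref{eq:hc}, $\nu(T)\leq C(h/r)|\Lambda|$.

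We then subtract $\frac12\cJ(\nu,\nu)+eM$. The attraction within $B$ and within $V$ cancels exactly, as do $e\nu(B)$ and $e\nu(V)$. There is no attraction between $B$ and $V$. Using (J) and $e=\mu_0+o(1)$ in the remaining terms, we find
\begin{align*}
\cG\geq{}&t\big(\nu(B)-\bar\rho|B|\big)+\int_A\Big(W(u)+\frac a2u^2\Big)-\tfrac12\cJ(u\1_A,u\1_A)\\
&-\cJ(u\1_A,u\1_{A^c})+\rho_0\,\cJ(u\1_B,\1_A)-\tfrac12\rho_0^2I(B)-C\delta|\Lambda|.
\end{align*}
Outside $A$, the second line involves only the values of $u$ on $A'$. Replacing these by the values of $u^P$ costs at most $C\cR_P(u)$. Since $\cJ(\1_B,\1_A)=I(B)$, the claim follows from \eqref{eq:FP}.
\end{proof}

\subsection{An interface that depends on the configuration}
For $K\geq1$, let $\cP_K(X)$ be the set of patterns for which every component of $\Lambda$ has at least $K$ cells and contains a particle of $X$. It includes the empty pattern, for which $G_P=0$.

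\begin{theorem}[All patterns at once]\label{thm:all}
For every particle number and every $K\geq1$,
\begin{equation}\label{eq:all}
\cG\geq\sup_{P\in\cP_K(X)}G_P(X)-Ch^{1/4}K^{-6}M.
\end{equation}
\end{theorem}

The proof rests on a union bound for operator inequalities. It uses exponential weights in the IMS formula, a device familiar from Agmon's decay estimates \cite{Agm}.

\begin{lemma}[Union bound]\label{lem:union}
Let $G_1,\dots,G_n$ be bounded, symmetric, locally Lipschitz functions on the $N$-particle hard-core configuration space. Assume that $\cG\geq G_j$ and $|\nabla G_j|^2\leq\kappa_j$, with constants $\kappa_j$. Then, for all $\beta>0$ and $p_1,\dots,p_n>0$,
$$
\cG\geq\max_j\Big(G_j-\frac{h^5\beta^2}4\kappa_j+\frac{\log p_j}\beta\Big)-\frac1\beta\log\sum_jp_j.
$$
\end{lemma}

\begin{proof}
We may assume that $\sum_jp_j=1$. Put
$$
G_j':=G_j-\frac{h^5\beta^2}4\kappa_j,\qquad\mathcal Z:=\sum_jp_j\exp(\beta G_j'),\qquad\Xi_j^2:=\frac{p_j\exp(\beta G_j')}{\mathcal Z}.
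$$
Then $\nabla\Xi_j=\frac\beta2\Xi_j\big(\nabla G_j-\sum_i\Xi_i^2\nabla G_i\big)$, so that $\sum_j|\nabla\Xi_j|^2\leq\frac{\beta^2}4\sum_j\Xi_j^2\kappa_j$. By \eqref{eq:IMS} and the positivity of relative entropy,
$$
\cG\geq\sum_j\Xi_j^2G_j'=\frac1\beta\log\mathcal Z+\frac1\beta\sum_j\Xi_j^2\log\frac{\Xi_j^2}{p_j}\geq\frac1\beta\log\mathcal Z.
$$
We conclude by keeping the largest term of $\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
\emph{Step 1. Smoothing.} The function $G_P$ depends only on $\nu(B)$ and on the masses $\nu(U)\in[0,\rho_*r^3]$ of the boxes $U\subset\Lambda$. It is Lipschitz in these numbers, with constant $C$ for the $\ell^1$ norm. We define $\tilde G_P$ by replacing $\nu(U)$ with
$$
\int\min\big\{1,\ h^{-1/2}\dist(x,U^c)\big\}\,d\nu(x),
$$
both for these boxes and for $U=B$. By \eqref{eq:hc},
$$
|\tilde G_P-G_P|\leq Ch^{1/2}r^{-1}|\Lambda|\leq Ch^{1/4}|\Lambda|.
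$$
Moreover $|\nabla_i\tilde G_P|\leq Ch^{5/2}\1_\Lambda(x_i)$, and $\Lambda$ contains at most $Ch^{-3}|\Lambda|$ particles. Hence, for small $h$,
\begin{equation}\label{eq:smooth}
\cG\geq\tilde G_P+\tfrac12\delta|\Lambda|\qquad\text{and}\qquad|\nabla\tilde G_P|^2\leq Ch^2|\Lambda|.
\end{equation}

\emph{Step 2. A rough localization of the particles.} Let $\sum_{z\in\Z^3}\xi_z^2=1$ be a smooth partition of unity on $\R^3$. We choose it so that each $\xi_z$ is supported in a cube of side $2K^3$ and $\sum_z|\nabla\xi_z|^2\leq CK^{-6}$. For $S\subset\Z^3$ with at most $N$ elements, put
$$
\Xi_S(X):=\Bigg(\sum_{\substack{(z_1,\dots,z_N)\\\{z_1,\dots,z_N\}=S}}\ \prod_{i=1}^N\xi_{z_i}(x_i)^2\Bigg)^{1/2}.
$$
These functions are symmetric and $\sum_S\Xi_S^2=1$. The Cauchy--Schwarz inequality gives $\sum_S|\nabla\Xi_S|^2\leq CNK^{-6}$, so the error in \eqref{eq:IMS} is at most $Ch^2K^{-6}M$.

On the support of $\Xi_S$, all particles lie in a fixed family of at most $CNK^9$ cells. Let $\cP_S$ be the set of patterns for which every component of $\Lambda$ has at least $K$ cells, one of them in this family. Then $\cP_K(X)\subset\cP_S$ on the support of $\Xi_S$.

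\smallskip
\emph{Step 3. Entropy.} There are at most $C^n$ connected unions of $n$ cells that contain a given cell. Let $p_P=\exp(-C_2|\Lambda|)$ with a large constant $C_2$. Summing over the components of $\Lambda$ independently, we get
$$
\log\sum_{P\in\cP_S}p_P\leq CNK^9\sum_{n\geq K}\big(3C\exp(-C_2)\big)^n\leq CNK^{-6}.
$$
We apply Lemma~\ref{lem:union} to the inequalities \eqref{eq:smooth}, for a finite subfamily of $\cP_S$, with $\beta=h^{-13/4}$. The losses proportional to $|\Lambda|$, including that from returning to $G_P$, add up to
$$
C\big(h^7\beta^2+\beta^{-1}+h^{1/4}\big)|\Lambda|\leq\tfrac12\delta|\Lambda|.
$$
Also $N/\beta=h^{1/4}M$. By monotone convergence,
$$
\cG\geq\sup_{P\in\cP_S}G_P-Ch^{1/4}K^{-6}M.
$$
Applying this to $\Xi_S\Psi$ and summing over $S$ gives \eqref{eq:all}.
\end{proof}

\section{The van der Waals functional}\label{sec:vdW}

In this section $u$ denotes an arbitrary measurable function with values in $[0,\rho_*]$. We use the following compactness and $\Gamma$-liminf theorem.

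\begin{theorem}[Alberti--Bellettini \cite{AB1,AB2}]\label{thm:AB}
Let $U$ be an open cube or ball and let $R_n\to\infty$. Assume that $R_n^{-2}\cF(u_n;R_nU)$ is bounded. Then a subsequence of $u_n(R_n\,\cdot)$ converges in $L^1(U)$ to a function $\rho_0\1_E$. Along this subsequence,
$$
\sigma\Per(E;U)\leq\liminf_{n\to\infty}R_n^{-2}\cF(u_n;R_nU).
$$
\end{theorem}

This is proved in \cite{AB2} for continuous double-well potentials and non-negative, even, integrable kernels with a finite first moment. Truncation reduces our statement to functions with values between the wells. By \cite{AB1}, the surface tension is given by one-dimensional profiles. Restricting the profiles as in \eqref{eq:sigma} does not change the infimum, as one sees by cutting off and mollifying a monotone profile.

\subsection{Contours}
We associate with $u$ a sequence of patterns by erasing its contours in order of size.

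\begin{lemma}[Erasing small contours]\label{lem:contours}
Let $0<\epsilon<1$. To every compactly supported $u$ one can associate patterns $P_k=(\Lambda_k,A_k,B_k)$, $k\geq0$, such that the following hold with $u_k:=u^{P_k}$.
\begin{itemize}
\item[(i)] Every component of $\Lambda_k$ has at least $2^k$ cells, and $u$ has positive integral over it.
\item[(ii)] $\cR_{P_k}(u)\leq\epsilon\,\cF(u_k)$ and $|\Lambda_k|\leq C_\epsilon\min\{\cF(u_k),\cF(u)\}$.
\item[(iii)] For every $\zeta>0$,
$$
\|u-\rho_0\1_{B_k}\|_1\leq\zeta\int u+C_{\epsilon,\zeta}\,\cF(u)+C\sum_{j<k}4^j|\Lambda_j|.
$$
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1. Blocks.} Let $0<\eta\leq\rho_0/4$ and let $R$ be a large integer. A \emph{block} is a cube $Q$ of the lattice $R\Z^3$, and $Q^*$ is the concentric cube of side $3R$. We call $Q$ \emph{full} if $\int_{Q^*}|u-\rho_0|\leq\eta R^3$, \emph{empty} if $\int_{Q^*}u\leq\eta R^3$, and \emph{bad} otherwise. A full block cannot equal or touch an empty one. All but finitely many blocks are empty.

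For $R\geq R(\eta)$, every bad block satisfies
\begin{equation}\label{eq:Peierls}
\cF(u;Q^*)\geq c\,\eta^{2/3}R^2,
\end{equation}
with $c$ independent of $\eta$. Otherwise Theorem~\ref{thm:AB} would produce a subset $E$ of a cube $U$ of side $3$ with $|E|,|U\setminus E|\geq\eta/\rho_0$ and $\sigma\Per(E;U)\leq c\eta^{2/3}$. For small $c$ this contradicts the relative isoperimetric inequality. We take $R=R(\eta)$.

\smallskip
\emph{Step 2. Erasing.} Distances and diameters now refer to the maximum norm, and $E^s$ is the closed $s$-neighborhood of $E$. Let $Z$ be the union of the bad blocks. The \emph{contours} are the components of $Z^{2R}$. Let $\Lambda_k$ be the union of the contours of diameter at least $2^k$, and put $Z_k:=Z\cap\Lambda_k$. Then $\Lambda_k=Z_k^{2R}$, and (i) holds.

Let $\theta$ be the indicator function of the union of the full blocks. Its distributional gradient is carried by $Z$. For a contour $\Gamma$, the measure $\1_\Gamma\nabla\theta$ coincides locally with $\nabla\theta$ or with $0$, so it is curl free. It is therefore the gradient of a function $\theta_\Gamma$ that vanishes outside the convex hull of $\Gamma$. We have $\theta=\sum_\Gamma\theta_\Gamma$, and we define
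$$
\theta_k:=\sum_{\Gamma\subset\Lambda_k}\theta_\Gamma.
$$
A contour of larger diameter than $\Gamma$ is connected, disjoint from $\Gamma$, and not contained in the convex hull of $\Gamma$. Thus $\theta_\Gamma$ vanishes on it. It follows that $\theta_k=\theta$ on $\Lambda_k$. Since $\theta_k$ is locally constant outside $Z_k$, it takes only the values $0$ and $1$.

The difference $\theta_j-\theta_{j+1}$ is supported in the convex hulls of the contours with diameter in $[2^j,2^{j+1})$. Such a contour has volume at least $2^j$, and its hull has volume at most $8^{j+1}$. Therefore
\begin{equation}\label{eq:erase}
\|\theta-\theta_k\|_1\leq8\sum_{j<k}4^j|\Lambda_j|.
\end{equation}

\emph{Step 3. Choice of the layer.} For an integer $R\leq s<2R$, let $A=Z_k^s$, and let $B$ be the union of the cells outside $A$ on which $\theta_k=1$. Then $P=(\Lambda_k,A,B)$ is a pattern, and
$$
\cR_P(u)=\int_{Z_k^{s+1}\setminus Z_k^s}|u-\rho_0\theta|.
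$$
We choose $s$ by De Giorgi's averaging argument. Let $n$ be the number of blocks in $Z_k$. The set $\Lambda_k$ consists of at most $125n$ blocks, and those outside $Z_k$ are full or empty. The sum of the above integrals over $s$ is thus at most $125n\eta R^3$. For some $s$ we have $\cR_P(u)\leq125n\eta R^2$, and this choice defines $P_k$.

For each block $Q\subset Z_k$ we have $Q^*\subset A_k$, so $u_k=u$ on $Q^*$. The cubes $Q^*$ overlap at most $27$ times, and \eqref{eq:Peierls} gives
$$
\min\{\cF(u_k),\cF(u)\}\geq c\,n\,\eta^{2/3}R^2.
$$
Hence $\cR_{P_k}(u)\leq C\eta^{1/3}\cF(u_k)$. Choosing $\eta$ small in terms of $\epsilon$ proves (ii).

\smallskip
\emph{Step 4. Proof of (iii).} Let $u_Q$ be the mean of $u$ over a block $Q$. Then
$$
\int_Q|u-u_Q|^2\leq C_R\,\cF(u;Q).
$$
To see this, divide the segment between $x,y\in Q$ into a fixed number of equal pieces, short enough that $J\geq c$ on their increments. Bound $|u(x)-u(y)|^2$ by the squared differences along these pieces, and integrate over $x$ and $y$.

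We have $u_Q\geq3\rho_0/4$ on a full block and $u_Q\leq\rho_0/4$ on an empty one. In either case, the part of $Q$ where $u$ and $u_Q$ lie on opposite sides of $\rho_0/2$ has measure at most $C_R\cF(u;Q)$. On the rest of an empty block, $u\leq CW(u)$ by \eqref{eq:W}. On the rest of a full block, $|u-\rho_0|\leq\zeta u+C_\zeta W(u)$. The bad blocks have total volume at most $C_\epsilon\cF(u)$. Altogether,
$$
\|u-\rho_0\theta\|_1\leq\zeta\int u+C_{\epsilon,\zeta}\,\cF(u).
$$
Combining this with \eqref{eq:erase} and $\|\theta_k-\1_{B_k}\|_1\leq|\Lambda_k|\leq C_\epsilon\cF(u)$ gives (iii).
\end{proof}

\subsection{Sharp interfaces in the whole space}
A charged drop may split into distant pieces. We allow for this by a standard concentration-compactness argument, as in \cite{FraLie}.

\begin{lemma}[Approximation by sets]\label{lem:sharp}
Let $\tau,E_*>0$, and let $M$ be sufficiently large in terms of them. Assume that $u$ has compact support, $\int u\leq2M$ and $\cF(u)\leq E_*M^{2/3}$. Then there is a set $\Omega$ with
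$$
\sigma\Per\Omega\leq M^{-2/3}\cF(u)+\tau\qquad\text{and}\qquad\|u(M^{1/3}\,\cdot)-\rho_0\1_\Omega\|_1\leq\tau.
$$
\end{lemma}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any admissible sequence $(M_n,u^{(n)})$ with $M_n\to\infty$. We may assume that $M_n^{-2/3}\cF(u^{(n)})$ has a limit $F_*$. Put $w_n=u^{(n)}(M_n^{1/3}\,\cdot)$. Constants in this proof may depend on $E_*$.

Let $E_n=M_n^{-1/3}B_0$, where $B_0$ is given by Lemma~\ref{lem:contours} for $u^{(n)}$ and $\epsilon=1/2$. By (ii) and (iii), the sets $E_n$ have bounded perimeter and volume, and $\|w_n-\rho_0\1_{E_n}\|_1\to0$.

Fix a small $\kappa>0$. If a cell $Q$ has $|E_n\cap Q|\leq\kappa^3$, the relative isoperimetric inequality gives $|E_n\cap Q|\leq C\kappa\Per(E_n;Q)$. These cells therefore contain a volume at most $C\kappa$ of $E_n$. The number of the other cells is bounded. Along a subsequence they lie in finitely many balls of a fixed radius $s$, whose centers $y_n^j$ move infinitely far apart.

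We apply Theorem~\ref{thm:AB} in the ball $U=\{|x|<s+1\}$. Along a further subsequence, $w_n(y_n^j+\cdot)\to\rho_0\1_{E^j}$ in $L^1(U)$ and $\sigma\sum_j\Per(E^j;U)\leq F_*$. The sets $E^j$ have total volume at most $C\kappa$ in the shell $s<|x|<s+1$. Hence there is an $s'\in(s,s+1)$ such that the sets $\tilde E^j=E^j\cap\{|x|<s'\}$ satisfy $\sigma\sum_j\Per\tilde E^j\leq F_*+C\kappa$. For small $\kappa$ and large $n$, the set $\Omega=\bigcup_j(y_n^j+\tilde E^j)$ has the required properties.
\end{proof}

\section{The liquid drop limit: Proof of Theorems~\ref{thm:energy} and~\ref{thm:shape}}\label{sec:proof}

We choose the parameters in the following order. First $\epsilon>0$ is small. Then $\delta\leq\epsilon^2$ is small in terms of $\epsilon$. Then $h$ is small in terms of $\epsilon$ and $\delta$. Finally $N\to\infty$. We write $\ELD=\ELD(\lambda)$ and
$$
\Sigma(N):=\frac{E_{\ell,\lambda}(N)-e_\ell N}{\ell N^{2/3}}\geq0.
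$$

We need two elementary facts about the Coulomb energy. The first is
\begin{equation}\label{eq:Coulomb}
|\cC-D(u)|\leq C(M+M^{4/3}).
\end{equation}
Indeed, by the hard core, pairs of boxes at distance at most $10$ contribute at most $CM$ to both terms. On any other pair of boxes the kernel varies by at most $C|x-y|^{-2}$, and $\int|x-y|^{-2}u(y)\,dy\leq CM^{1/3}$. The second fact is
\begin{equation}\label{eq:DLip}
|D(w)-D(w')|\leq C\|w-w'\|_1
\end{equation}
for functions with values in $[0,\rho_*]$ and integrals at most $C$. It holds because their Coulomb potentials are bounded.

\subsection{Lower bound by the van der Waals functional}\label{sec:t}
For each configuration $X$, let $P_k=(\Lambda_k,A_k,B_k)$ and $u_k$ be given by Lemma~\ref{lem:contours} for $u=u_X$, with $\epsilon/(2C_1)$ in place of $\epsilon$. We put $d_k:=\|u-\rho_0\1_{B_k}\|_1$ and note that $\|u-u_k\|_1\leq d_k$.

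\begin{lemma}\label{lem:lower}
Let $\Psi$ be a normalized $N$-particle wave function, translated so that \eqref{eq:translate} holds. If $k\geq0$ and $4^k\av\cG\leq hM$, then $\av{d_k}\leq\delta M/4$ and
\begin{equation}\label{eq:lower}
\av\cG\geq(1-\epsilon)\av{\cF(u_k)}+\tfrac12t\delta M-Ch^{1/4}2^{-6k}M.
\end{equation}
\end{lemma}

\begin{proof}
We have $\nu(B_j)\geq M-d_j$ and $\rho_0|B_j|\leq M+d_j$. For small $\delta$, Lemma~\ref{lem:contours}(ii) therefore gives
$$
G_{P_j}(X)\geq(1-\epsilon)\cF(u_j)+t(\delta M-2d_j).
$$
By (i), $P_j\in\cP_{2^j}(X)$. Hence, whenever $\av{d_j}\leq\delta M/4$, Theorem~\ref{thm:all} yields \eqref{eq:lower} with $j$ in place of $k$. Since $t\geq0$, it then follows from (ii) that
\begin{equation}\label{eq:Lambda}
\av{|\Lambda_j|}\leq C_\epsilon\big(\av\cG+h^{1/4}2^{-6j}M\big).
\end{equation}

We prove $\av{d_i}\leq\delta M/4$ for $0\leq i\leq k$ by induction. Assume this bound for all $j<i$, which is no assumption when $i=0$. Lemma~\ref{lem:MF} and \eqref{eq:translate} give $\av{\cF(u)}\leq\av\cG+o(1)M=o(1)M$. By (iii) with $\zeta=\delta/8$, and by \eqref{eq:Lambda},
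$$
\av{d_i}\leq\frac\delta8M+C_{\epsilon,\delta}\av{\cF(u)}+C_\epsilon\big(4^k\av\cG+h^{1/4}M\big)\leq\Big(\frac\delta8+o(1)\Big)M.
$$
The $o(1)$ does not depend on $i$ or $k$, so the induction closes for small $h$.
\end{proof}

By \eqref{eq:e}, there are wave functions with $\av\cG/M\to0$ as $N\to\infty$. For each fixed $k$, Lemma~\ref{lem:lower} applies to them when $N$ is large, and gives $t\delta\leq C2^{-6k}$. As $k$ is arbitrary,
\begin{equation}\label{eq:t0}
t=0.
\end{equation}

\subsection{Upper bound on the energy}
We show that
\begin{equation}\label{eq:upper}
\limsup_{N\to\infty}\Sigma(N)\leq\ELD+C\epsilon.
\end{equation}

\subsubsection*{Step 1. A trial state}
Choose a smooth bounded set $\Omega$ with $\rho_0|\Omega|=1$ and $\cE_\lambda(\Omega)\leq\ELD+\epsilon$. Choose a profile $\phi$ whose energy in \eqref{eq:sigma} is at most $\sigma+\epsilon$, and $s_0$ such that $\phi$ is constant on each side of $[-s_0,s_0]$. These choices depend only on $\epsilon$.

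For a large number $m$, let $\varrho$ be the signed distance to the boundary of $m^{1/3}\Omega$, positive inside, and put $\varphi=\phi\circ\varrho$. Within a bounded distance of this boundary,
$$
\varrho(y)-\varrho(x)=\nabla\varrho(x)\cdot(y-x)+O(m^{-1/3})\qquad\text{for }|x-y|\leq1.
$$
Integrating in normal coordinates, we obtain for large $m$
$$
\cF(\varphi)\leq m^{2/3}(\sigma+2\epsilon)\Per\Omega.
$$
Let $A$ be the union of the cells that meet $\{|\varrho|\leq s_0+2\}$, and let $B$ be the union of the other cells in $m^{1/3}\Omega$. Then $\varphi=\varphi\1_A+\rho_0\1_B$ and $\Per B\leq6|A|\leq C_\epsilon m^{2/3}$.

By \eqref{eq:t0}, we may use the state of Lemma~\ref{lem:bulk}(b) in $B$. We take its product with the state of Lemma~\ref{lem:MF}(b) in $A$. By independence and (J), the mean interaction between the two is $-\rho_0\cJ(\varphi\1_A,\1_B)+O(\delta)|A|$. Adding the energies and using $e=\mu_0+o(1)$ and \eqref{eq:FP}, we get
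$$
\av\cG\leq\cF(\varphi)+C\delta|A|.
$$
For large $m$ this state also satisfies $M\leq Cm$ and
\begin{equation}\label{eq:trial}
\av{\|u(m^{1/3}\,\cdot)-\rho_0\1_\Omega\|_1}\leq C\delta.
\end{equation}
By \eqref{eq:Coulomb} and \eqref{eq:DLip}, and since $\delta$ is small in terms of $\epsilon$,
$$
\av{\cG+\lambda\cC/m}\leq m^{2/3}(\ELD+C\epsilon).
$$

\subsubsection*{Step 2. Fixing the particle number}
By \eqref{eq:trial}, we have $|M-m|\leq\epsilon m$ with probability at least $1-C\epsilon$. The operator $\cG+\lambda\cC/m$ is non-negative. Hence there is a particle number $N'$ with $|h^3N'-m|\leq\epsilon m$ for which its infimum is at most $m^{2/3}(\ELD+C\epsilon)$.

Given a large $N$, we take $m=h^3N/(1+\epsilon)$, so that $0\leq N-N'\leq2\epsilon N$. We place the missing particles in an approximate ground state far away. The coupling constant $\lambda/(h^3N)$ is at most $\lambda/m$, and at most the one belonging to $N-N'$ particles. With $\Sigma(0):=0$, this gives
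$$
\Sigma(N)\leq\ELD+C\epsilon+\Big(\frac{N-N'}N\Big)^{2/3}\Sigma(N-N').
$$
By induction, $\Sigma$ is bounded. Its upper limit $\bar\Sigma$ then satisfies $\bar\Sigma\leq\ELD+C\epsilon+(2\epsilon)^{2/3}\bar\Sigma$, so that $\bar\Sigma\leq\ELD+C\epsilon^{2/3}$. The number $\bar\Sigma$ does not depend on $\epsilon$ or $\delta$. Using this bound with $\epsilon^{3/2}$ in place of $\epsilon$, and decreasing $h$ accordingly, we obtain \eqref{eq:upper}.

\subsection{Conclusion}
Let $\Psi_N$ be as in Theorem~\ref{thm:shape}. Such sequences exist, and we may translate them so that \eqref{eq:translate} holds. By \eqref{eq:upper}, $\av\cG\leq CM^{2/3}$ for large $N$. Choose $k$ with $2^k\leq M^{1/12}<2^{k+1}$. Then, for large $N$,
$$
4^k\av\cG\leq CM^{5/6}\leq hM\qquad\text{and}\qquad2^{-6k}M\leq CM^{1/2}.
$$
Put $w:=u(M^{1/3}\,\cdot)$ and consider the non-negative random variable
$$
Y:=M^{-2/3}\cF(u_k)+\lambda D(w).
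$$
Lemma~\ref{lem:lower} and \eqref{eq:Coulomb} show that, for large $N$,
\begin{equation}\label{eq:Y}
(1-\epsilon)\av Y\leq\Sigma(N)+\epsilon.
\end{equation}
Since $\av{d_k}\leq\epsilon^2M$, the event $d_k\leq\epsilon M$ has probability at least $1-\epsilon$.

Suppose that this event occurs and that $Y\leq\ELD+1$. We apply Lemma~\ref{lem:sharp} to $u_k$, with accuracy $\epsilon$. Together with \eqref{eq:DLip}, it gives a set $\Omega$ such that
\begin{equation}\label{eq:Omega}
\|w-\rho_0\1_\Omega\|_1\leq2\epsilon\qquad\text{and}\qquad\cE_\lambda(\Omega)\leq Y+C\epsilon.
\end{equation}
In particular $|\rho_0|\Omega|-1|\leq2\epsilon$, and a dilation shows that $\cE_\lambda(\Omega)\geq\ELD-C\epsilon$. Thus $Y\geq\ELD-C\epsilon$ on the whole event $d_k\leq\epsilon M$. Since $Y\geq0$ everywhere,
\begin{equation}\label{eq:Yminus}
\av{(\ELD-Y)_+}\leq C\epsilon.
\end{equation}
By \eqref{eq:Y}, this implies $\liminf_{N\to\infty}\Sigma(N)\geq\ELD-C\epsilon$. Together with \eqref{eq:upper}, it proves Theorem~\ref{thm:energy}.

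Finally, \eqref{eq:upper}, \eqref{eq:Y} and \eqref{eq:Yminus} give $\av{(Y-\ELD)_+}\leq C\epsilon$ for large $N$. With probability at least $1-C\sqrt\epsilon$ we therefore have both $d_k\leq\epsilon M$ and $Y\leq\ELD+\sqrt\epsilon$. The set in \eqref{eq:Omega} then satisfies
$$
\cE_\lambda(\Omega)\leq\ELD+C\sqrt\epsilon\qquad\text{and}\qquad d(X,\Omega)\leq2\epsilon+CM^{-1/3},
$$
where $X$ is expressed in the original units. Choosing $\epsilon$ small in terms of $\tau$ proves Theorem~\ref{thm:shape}.\qed

\end{document}
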